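\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Uniqueness in law with weak-$L^d$ drifts]{Uniqueness in law for stochastic equations with weak-$L^d$ drifts of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Singular drifts, uniqueness in law, Lorentz spaces, Hardy-type singularities, a priori estimates}
\subjclass{60H10, 60J60, 35B45}

\begin{abstract}
In this paper we prove uniqueness in law, from every starting point, for the equation
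\[
dX_t=b(X_t)\,dt+dW_t\quad\text{in }\R^d,\ d\ge3,
\]
where $b$ belongs locally to the Lorentz space $L^{d,\infty}$. No condition is imposed on the size of $b$ or on its divergence, and uniqueness holds among all weak solutions. We also show that, at positive times, every solution has locally finite energy away from a locally finite set of points. Uniqueness can fail if the Hardy bound $C/|x|$ is enlarged by the factor $\log\log(1/|x|)$.
\end{abstract}
\maketitle

\section{Introduction}

We study the uniqueness of weak solutions of the stochastic equation
\begin{equation}\label{sde}
X_t=x+\int_0^t b(X_s)\,ds+W_t,\qquad t\ge0,
\end{equation}
where $W$ is a Brownian motion in $\R^d$, $d\ge3$, and the vector field $b$ has singularities of critical order. The prototype is the Hardy drift
\begin{equation}\label{hardy}
b(x)=-c\,\frac{x}{|x|^2},
\end{equation}
which lies in the Lorentz space $L^{d,\infty}$ but not in $L^d_{\rm loc}$. Here the size of $c$ matters. For $c>(d-2)/2$ the process reaches the origin, and for large $c$ no solution starts from it (see \cite{bfgm}).

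In the case $b\in L^p$, $p>d$, equation \eqref{sde} is well posed even in the strong sense (see \cite{kr}). Uniqueness in law is also known for drifts in the Kato class \cite{bc} and in $L^d$ \cite{k1}. In all these classes the drift becomes small under blow-up, so that it can be treated as a perturbation of the Laplacian.

In the case $b\in L^{d,\infty}$ this is no longer so. Kinzebulatov and Sem\"enov \cite{ks1} constructed a Feller family of solutions for a class of drifts containing those with small $L^{d,\infty}$ norm. R\"ockner and Zhao \cite{rz} proved existence, and uniqueness among the solutions which satisfy a Krylov estimate, when the norm is small or $\operatorname{div}b$ is suitably integrable. Krylov \cite{k2,k3} treated drifts with small Morrey norm. His uniqueness theorems are conditional in general, and unconditional for certain exponents. The works \cite{rz,k2,k3} also allow $b$ to depend on time. We refer to \cite{kin} for a survey.

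As regards larger drifts without a divergence condition, existence was obtained in \cite{ks2} for all form-bounded fields below the strength corresponding to $c=(d-2)/2$ in \eqref{hardy}. The question of uniqueness was left aside there. In that range, uniqueness is known among the solutions constructed by regularizing the drift (see \cite{kv}). On the negative side, Zhao \cite{z} showed that uniqueness in law can fail for $b\in L^p+L^\infty$, $d/2<p<d$.

Our aim is to settle the uniqueness problem for time-independent drifts in $L^{d,\infty}_{\rm loc}$. We prove that \emph{any two weak solutions of \eqref{sde} with the same starting point have the same law}. For such drifts this improves the results above in two respects. First, the norm and the divergence of $b$ are arbitrary. Second, the solutions need only satisfy $\int_0^t|b(X_s)|\,ds<\infty$, which is required to write \eqref{sde}. Thus the size of the drift can obstruct existence, but never uniqueness.

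The starting point is a rearrangement estimate, by which $b$ concentrates in only a few balls of each radius. A count of this kind is familiar from the Navier--Stokes equations in weak $L^3$ (see \cite{cwy}). The union of these balls may be dense, and we have no a priori bound for a solution inside them. The main new tool is a Lipschitz barrier with a well around each ball, so that passages through the balls can only increase the barrier. It allows us to confine the singular behavior to isolated points. At these points we use a Harnack inequality and a decomposition into excursions. This last idea comes from the theory of discontinuous diffusion matrices \cite{bp}; see \cite{cef,k0,s} for related results.

The results are stated in Section 3, together with an example on the optimality of the assumption. Section 4 contains the a priori estimates, and the proofs are completed in Section 5.

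\section{Notation and preliminaries}

We write $B(z,r)$ for open balls and $B_r=B(0,r)$. A set is $r$-separated if its distinct points are at distance at least $r$. Let $X$ be the coordinate process on $C([0,\infty);\R^d)$, with the right-continuous filtration $(\mathcal F_t)$. We denote by $\tau_G$ the exit time from an open set $G$, and by $T_F=\inf\{t\ge0:X_t\in F\}$ the entrance time into $F$. We put
\[
A_t=\int_0^t|b(X_s)|\,ds,\qquad I_t=\int_0^t|b(X_s)|^2ds,\qquad \zeta=\inf\{t:I_t=\infty\},
\]
and call $I_t$ the energy. Wiener measure starting at $x$, and the expectation with respect to it, are denoted by $\W_x$.

Let $\PP(x)$ be the set of probability measures under which $X_0=x$, $A_t<\infty$ for all $t$, and the process $W$ defined by \eqref{sde} is an $(\mathcal F_t)$-Brownian motion. These are the laws of the weak solutions, and we call them solutions starting at $x$. The set $\PP(x)$ may be empty.

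We often use two standard facts. If $P\in\PP(x)$ and $\sigma$ is a stopping time, then a.s.\ on $\{\sigma<\infty\}$ the conditional law of $X_{\sigma+\cdot}$ given $\mathcal F_\sigma$ belongs to $\PP(X_\sigma)$ (see \cite[Chapter 6]{sv}). We call this \emph{restarting} at $\sigma$. Moreover, $(X_{r^2t}-z)/r$ solves the equation with drift $rb(z+ry)$.

\subsection{Rearrangements and concentration sets}
Let $f\ge0$ be a Borel function with bounded support and
\[
\|f\|_{d,\infty}:=\sup_{t>0}t\,|\{f>t\}|^{1/d}\le K.
\]
Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $d$ and $K$. The decreasing rearrangement satisfies $f^*(s)\le Ks^{-1/d}$, so the Hardy--Littlewood inequality gives
\begin{equation}\label{hl}
\int_E f^2\le\int_0^{|E|}f^*(s)^2ds\le\frac{d}{d-2}K^2|E|^{1-2/d}.
\end{equation}
Define
\[
\Theta(z,r)=r^{2-d}\int_{B(z,r)}f^2 .
\]
This function is continuous in $z$. Both $\Theta$ and $\|f\|_{d,\infty}$ are invariant under the scaling above.

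\begin{prop}\label{count}
A $2r$-separated subset of $\{\Theta(\cdot,r)\ge\delta\}$ has at most $C\delta^{-d/2}$ points. Hence every subset of $\{\Theta(\cdot,r)\ge\delta\}$ is covered by at most $C\delta^{-d/2}$ balls of radius $2r$ with centers in that subset.
\end{prop}
\begin{proof}
For $n$ such points, \eqref{hl} gives $n\delta r^{d-2}\le C(nr^d)^{1-2/d}$. For the covering, take a maximal separated subset.
\end{proof}

For $j\ge1$ put $r_j=2^{-j}$ and $V_j=\{\Theta(\cdot,r_j)\ge j^{-8}\}$. Let $S_j$ be a maximal $2r_j$-separated subset of $V_j$, so that $\#S_j\le Cj^{4d}$. We set
\begin{gather*}
U_J=\bigcup_{j\ge J}\bigcup_{z\in S_j}B(z,2r_j),\qquad g_J=f\,1_{\R^d\setminus U_J},\\
N(f)=\{x:\operatorname{dist}(x,V_j)<r_j^{1/2}\text{ for infinitely many }j\}.
\end{gather*}
Then $V_j\subset U_J$ for $j\ge J$, and the sum of the radii of the balls in $U_J$ tends to $0$ as $J\to\infty$. The Borel set $N(f)$ has Hausdorff dimension zero. In particular it is polar for Brownian motion.

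For $g\ge0$ we introduce the Kato-type quantities
\[
\kappa(g,r)=\sup_x\int_{B(x,r)}\Big(\frac{g(y)}{|x-y|^{d-1}}+\frac{g(y)^2}{|x-y|^{d-2}}\Big)dy,\qquad\kappa(g)=\kappa(g,\infty).
\]

\begin{prop}
For $j\ge J$ and every ball $B$ of radius $r_J/4$,
\begin{equation}\label{kato}
\kappa(g_J,r_j/2)\le Cj^{-3},\qquad \kappa(g_J1_B)\le CJ^{-3}.
\end{equation}
Moreover,
\begin{equation}\label{pot}
\Pi(x):=\int\frac{f(y)^2}{|x-y|^{d-2}}\,dy\le CJ^{-7}+2^{Jd}\int f^2\qquad\text{for }x\notin U_J.
\end{equation}
\end{prop}
\begin{proof}
Let $i\ge J$. Either $g_J$ vanishes on $B(x,r_i/2)$, or this ball is contained in $B(y,r_i)$ for some $y\notin V_i$. In both cases
\[
\int_{B(x,r_i/2)}g_J^2\le i^{-8}r_i^{d-2},\qquad\int_{B(x,r_i/2)}g_J\le Ci^{-4}r_i^{d-1}.
\]
Summation over dyadic annuli gives the first inequality in \eqref{kato}. The second follows, since projecting $x$ onto $\overline B$ does not increase its distance from the points of $B$. For \eqref{pot}, sum over the same annuli using $\Theta(x,r_i)<i^{-8}$.
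\end{proof}

\section{Statement of the problem and main results}

We consider equation \eqref{sde} with $d\ge3$, where $b\colon\R^d\to\R^d$ is a Borel function such that
\begin{equation}\label{hyp}
\big\||b|1_{B_\ell}\big\|_{d,\infty}<\infty\qquad\text{for every }\ell\in\mathbb N.
\end{equation}
Our main result is the following.

\begin{theo}\label{main}
Suppose that \eqref{hyp} holds. Then, for every $x\in\R^d$, the set $\PP(x)$ has at most one element.
\end{theo}

Together with known existence theorems, it gives well-posedness in the following cases. Here $|b|^\sharp$ is the Schwarz symmetrization of $|b|$.

\begin{cor}
Let $|b|\in L^{d,\infty}(\R^d)$, and suppose that one of the following holds:
\begin{itemize}
\item[(i)] $|b|^\sharp(x)\le c/|x|$ with $c<(d-2)/2$;
\item[(ii)] $\operatorname{div}b=0$.
\end{itemize}
Then $\PP(x)$ has exactly one element for every $x\in\R^d$.
\end{cor}

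Indeed, $X_{2t}$ has drift $2b$ and noise $\sqrt2\,W$. In case (i), the Hardy--Littlewood, Hardy and P\'olya--Szeg\H o inequalities give $\int|2b|^2\varphi^2\le\delta\int|\nabla\varphi|^2$ with $\delta=16c^2/(d-2)^2<4$. Under this condition a solution exists from every point by \cite[Theorem 1]{ks2}. In case (ii), existence from every point is contained in \cite[Theorem 1.1(b)]{rz}. These solutions, given on a bounded time interval, extend to $[0,\infty)$ by measurable selection and concatenation.

The proof of Theorem \ref{main} rests on a regularity result for arbitrary solutions. From now on we put
\[
N=\bigcup_{\ell\in\mathbb N}N(|b|1_{B_\ell}),
\]
a Borel set of Hausdorff dimension zero.

\begin{theo}\label{energy}
Suppose that \eqref{hyp} holds. There is a locally finite set $\Sigma\subset\R^d$, depending only on $b$, with the following property. For every $x$ and every $P\in\PP(x)$, almost surely
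\[
\int_s^t|b(X_r)|^2dr<\infty
\]
whenever $0<s<t$ and $X$ does not meet $\Sigma$ during $[s,t]$. If $x\notin N$, this also holds with $s=0$.
\end{theo}

\begin{rem}
Assumption \eqref{hyp} is optimal up to an iterated logarithm. Let $\beta(s)=25s^{-1}\log\log(1/s)$ for $0<s\le e^{-e}$, and let $\beta$ be constant on $[e^{-e},\infty)$. Writing $x=(x_1,x')$, put
\[
b(x)=\operatorname{sign}(x_1)\,\beta(|x_1|)\,1_{\{|x'|<|x_1|\}}\,e_1 .
\]
This field is bounded away from the origin, and $|b(x)|\le C|x|^{-1}\log\log(1/|x|)$ near it. We claim that $\PP(0)$ has at least two elements.

The solutions of $dY=\beta(Y)dt+dW^1$ starting at $\eps>0$ stay positive, because $\beta(s)\ge1/s$ near $0$. As $\eps\downarrow0$ they decrease to a process $Y\ge0$. By monotone convergence $Y_t=H_t+W^1_t$, where $H_t=\int_0^t\beta(Y_s)ds$ and $\beta(0)=\infty$. Let $\phi(t)=2(t\log\log(1/t))^{1/2}$. By the law of the iterated logarithm, $\sup_{s\le t}|W_s|\le\phi(t)$ for small $t$. If also $H_t\le2\phi(t)$, then $Y\le3\phi(t)$ on $[0,t]$. Hence $2\phi(t)\ge t\beta(3\phi(t))$, that is,
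\[
24\log\log\frac1t\ge25\log\log\frac1{3\phi(t)},
\]
which is false for small $t$. Therefore $Y_t>\phi(t)\ge|W'_t|$ for all small $t>0$.

Thus $(Y,W')$ solves \eqref{sde} up to the positive stopping time $1\wedge\inf\{t>0:Y_t\le|W'_t|\}$. At that time it is away from the origin, since $W'$ does not return to $0$. It can be continued for all times: as $b(x)\cdot x\ge0$, the process $|X|^{2-d}$ is a local supermartingale, so the origin is not reached. We obtain a solution whose first coordinate is positive for small $t>0$. Its reflection in $\{x_1=0\}$ is a solution with a different law.
\end{rem}

\begin{rem}
The assumption $d\ge3$ enters through \eqref{hl} and through the transience of Brownian motion. We make no claim for $d=2$, for time-dependent drifts, or for form-bounded drifts which do not satisfy \eqref{hyp}.
\end{rem}

\section{A priori estimates and barriers}

We begin with an occupation estimate. Its second part is a version of the usual perturbation argument for Kato drifts (compare \cite{cz,bc}).

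\begin{prop}\label{occ}
Let $P\in\PP(x)$.
\begin{itemize}
\item[(i)] The time spent in a given Lebesgue null set is a.s.\ zero.
\item[(ii)] There is $\kappa_0=\kappa_0(d)>0$ with the following property. If $\sigma$ is a stopping time, $|b(X_t)|\le g(X_t)$ for $t<\sigma$, and $\kappa(g)\le\kappa_0$, then $EI_\sigma<\infty$.
\end{itemize}
\end{prop}
\begin{proof}
Suppose first that $\sigma$ and $A_\sigma$ are bounded, and let $\rho(F)=E\int_0^\sigma1_F(X_t)dt$. For $0\le\varphi\in C_c^\infty$, let $u\ge0$ be the Newtonian potential with $-\frac12\Delta u=\varphi$. It\^o's formula gives $\int\varphi\,d\rho\le u(x)+\int|b||\nabla u|\,d\rho$. Hence
\[
\rho\le c_0G+c_0|\cdot|^{1-d}*(|b|\rho),\qquad G(y)=|x-y|^{2-d},\quad c_0=c_0(d).
\]
Since $|b|\rho$ is a finite measure, the right-hand side is locally integrable. So $\rho$ has a density, and (i) follows by localization.

For (ii), replace $g$ by $\min(g,|b|)$, so that $g\rho=|b|\rho\in L^1$. Put $L\psi=|\cdot|^{1-d}*(g\psi)$. For $\psi\ge0$ we have $\int gL\psi\le\kappa(g)\int g\psi$. Moreover $LG\le2^{d-1}\kappa(g)G$, because
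\[
|z-y|^{1-d}|y-x|^{2-d}\le2^{d-2}|z-x|^{2-d}\big(|z-y|^{1-d}+|y-x|^{1-d}\big).
\]
If $\kappa_0$ is small, $\psi=(\rho-2c_0G)^+$ therefore satisfies $\psi\le c_0L\psi$, and $\int g\psi\le\frac12\int g\psi<\infty$. Thus $g\psi=0$, and then $\psi=0$. This gives $EI_\sigma\le2c_0\kappa_0$, and the general case follows by monotone convergence.
\end{proof}

From now on $a=1/16$. The next theorem is the main estimate of the paper. Observe that $K$ is arbitrary, and that the starting point may lie where $b$ concentrates.

\begin{theo}\label{barrier}
There is $\delta_1=\delta_1(d,K)>0$ with the following property. If $f=|b|1_{B_1}$ satisfies $\|f\|_{d,\infty}\le K$ and $\int f^2<\delta_1$, then
\[
P\big(T_{\overline B_{a^2}}<\tau_{B_1}\big)\le\tfrac18\qquad\text{for all }|x|=a,\ P\in\PP(x).
\]
\end{theo}
\begin{proof}
Fix a smooth function $h\le0$ equal to $-(a^2/|y|)^{d-2}$ for $|y|\ge a^2$, and put $\Lambda=\|\nabla h\|_\infty+2$. Let $J$ be a power of $2$, which will be taken large in terms of $d$ and $K$. The constants below do not depend on $J$. Put $g=g_J$, and choose $\delta_1$ so small that $2^{(J+1)d}\int(f+f^2)\le J^{-3}$. By \eqref{kato},
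\[
\kappa(g)\le CJ^{-3},\qquad\kappa(g,r)\le C|\log r|^{-3}\quad(0<r\le1/2).
\]
The same bounds hold for the mollifications $g^\gamma$, $0<\gamma<1$. Let $w$ be the Newtonian potential with $\frac12\Delta w=g^\gamma$, and put $u_0=h+\Lambda w$. Uniformly in $\gamma$, we have $\|\nabla u_0\|_\infty\le\Lambda-1$, $|u_0-h|\le CJ^{-3}$ on $\overline B_1$, and
\begin{equation}\label{mod}
|\nabla u_0(y)-\nabla u_0(y')|\le C|\log R|^{-3}\qquad\text{if }|y-y'|\le R\le1/16 .
\end{equation}
To check \eqref{mod}, split the integrals for $\nabla w$ along $\partial B(y,\sqrt R)$. The inner part contributes at most $C\kappa(g,2\sqrt R)$, and the outer part at most $C\sqrt R\,\kappa(g)$.

\smallskip
\emph{Step 1. Covering $U_J$ by well separated balls.}
For $m\in\{J,2J,4J,\dots\}$ put
\[
Z=\bigcup_{m\le j<2m}S_j,\qquad n=\lfloor m^{1/4}\rfloor,\qquad\lambda=2^{-m/(8n)},\qquad t_i=2^{-m/2}\lambda^{4i}\quad(0\le i\le n).
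\]
Then $t_n=2^{-m}$ and $\#Z\le Cm^{4d+1}<2^n$. So each $z\in Z$ satisfies
\begin{equation}\label{half}
2\,\#\big(Z\cap B(z,t_i)\big)>\#\big(Z\cap B(z,t_{i-1})\big)
\end{equation}
for some $1\le i\le n$. Let $Y_{m,i}$ be a maximal $2t_i$-separated set of points of $Z$ satisfying \eqref{half}.

This set is in fact $t_{i-1}/2$-separated. Otherwise, for two of its points, the two balls of radius $t_i$ would be disjoint and contained in both balls of radius $t_{i-1}$. By \eqref{half}, each would contain more points of $Z$ than the other. Moreover, since $r_j\le t_n$ for $j\ge m$, the balls $B(z,4t_i)$, $z\in Y_{m,i}$, $1\le i\le n$, cover all the balls of $U_J$ with $m\le j<2m$.

Enumerate the pairs $(m,i)$ lexicographically by $k=1,2,\dots$. Write $m_k$, $\lambda_k$, $Y_k$, $s_k$ for the corresponding $m$, $\lambda$, $Y_{m,i}$, $t_{i-1}$, and put
\[
R_k=\lambda_ks_k,\qquad\varrho_k=\lambda_k^2s_k,\qquad\eps_k=1/|\log\lambda_k|.
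\]
Then $s_k\le2^{-m_k/2}$ and $s_{k+1}=\lambda_k^4s_k$, also when $m$ changes. The set $Y_k$ is $s_k/2$-separated. Since $\eps_k$ is comparable to $m_k^{-3/4}$, for large $J$ we have
\begin{equation}\label{par}
\lambda_k\Big(1+\sum_{i\le k}\#Y_i\Big)\le m_k^{-3},\qquad\eps_k\ge c\,m_k^{-3/4},\qquad\sum_k\eps_k\le CJ^{-1/2}.
\end{equation}
We call the closed balls $\overline B(z,4s_{k+1})$, $z\in Y_k$, the \emph{traps} of index $k$.

\smallskip
\emph{Step 2. The barrier.}
Fix a smooth $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_k(y)=\chi(\eps_k\log(|y|/\varrho_k))$. This function equals $1$ on $B_{\varrho_k}$ and vanishes outside $B_{R_k}$, and $|y||\nabla\chi_k|+|y|^2|D^2\chi_k|\le C\eps_k$. Let $\psi_k$ be the smooth radial function with
\[
\psi_k(0)=0,\qquad\Delta\psi_k=\frac{\chi(|y|/R_k-1)}{(\varrho_k^2+|y|^2)^{1/2}}.
\]
Integration in the radial variable gives
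\begin{gather*}
0\le\psi_k\le CR_k,\qquad|\nabla\psi_k|\le C\min\{1,(R_k/|y|)^{d-1}\},\qquad|D^2\psi_k|\le C/\varrho_k,\\
\frac{|y|^2}{4d\varrho_k}\le\psi_k(y)\le\frac{|y|^2}{2d\varrho_k}\qquad\text{for }|y|\le\varrho_k.
\end{gather*}
For $|\xi|\le\Lambda$, the Laplacian of $\chi_k(y)\,\xi\cdot y$ is supported in $\{\varrho_k\le|y|\le R_k\}$ and is bounded by $C\eps_k/|y|$. Hence there is $C_1=C_1(d)\ge1$ such that
\[
\Phi_{k,\xi}(y)=-\chi_k(y)\,\xi\cdot y+C_1\eps_k\psi_k(y)
\]
is subharmonic in $\R^d$. It satisfies
\begin{equation}\label{Phi}
|\Phi_{k,\xi}|\le CR_k,\qquad|D^2\Phi_{k,\xi}|\le\frac C{\varrho_k},\qquad|\nabla\Phi_{k,\xi}+\chi_k\xi|\le C\eps_k\min\Big\{1,\frac{R_k}{|y|}\Big\}.
\end{equation}
We define recursively
\[
u_k(y)=u_{k-1}(y)+\sum_{z\in Y_k}\Phi_{k,\nabla u_{k-1}(z)}(y-z),
\]
and claim that $\|\nabla u_k\|_\infty\le\Lambda$ for all $k$.

Assume this for the indices less than $k$. We have $\varrho_i\ge s_k$ for $i<k$. Hence, for $|y-z|\le R_k$, estimates \eqref{mod}, \eqref{par} and \eqref{Phi} give
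\begin{equation}\label{osc}
|\nabla u_{k-1}(y)-\nabla u_{k-1}(z)|\le Cm_k^{-3}+CR_k\sum_{i<k}\frac{\#Y_i}{\varrho_i}\le Cm_k^{-3}.
\end{equation}
Given $y$, at most one $z\in Y_k$ satisfies $|y-z|<s_k/4$. The other points of $Y_k$ contribute at most $C\lambda_k\#Y_k\le Cm_k^{-3}$ to $|\nabla u_k(y)|$. If there is such a $z$, put $\vartheta=\chi_k(y-z)$. Then
\[
\nabla u_k(y)=(1-\vartheta)\nabla u_{k-1}(y)+\vartheta\big(\nabla u_{k-1}(y)-\nabla u_{k-1}(z)\big)+O(\eps_k).
\]
In either case \eqref{osc} yields $\|\nabla u_k\|_\infty\le\|\nabla u_{k-1}\|_\infty+C\eps_k$. The claim follows from \eqref{par} if $J$ is large.

By \eqref{par} and \eqref{Phi} we also have
\begin{equation}\label{tail}
\|u_l-u_k\|_\infty\le C\sum_{i>k}R_i\,\#Y_i\le Cs_{k+1}\qquad(l\ge k\ge0).
\end{equation}
In particular $|u_l-h|\le CJ^{-3}$ on $\overline B_1$.

Now let $z\in Y_k$. On $\overline B(z,\varrho_k)$ we have $\chi_k(\cdot-z)=1$. By the estimates above, the gradient of $u_k-C_1\eps_k\psi_k(\cdot-z)$ is at most $Cm_k^{-3}$ there. Since $s_{k+1}=\lambda_k^2\varrho_k$, the bounds on $\psi_k$ and \eqref{tail} give, for large $J$ and all $l\ge k$,
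\begin{equation}\label{well}
\min_{\partial B(z,\varrho_k)}u_l-\max_{\overline B(z,4s_{k+1})}u_l\ge\Big(\frac{\eps_k}{8d}-Cm_k^{-3}\Big)\varrho_k>0 .
\end{equation}

\smallskip
\emph{Step 3. The barrier along a solution.}
For $M\in\mathbb N$, let $\sigma$ be the minimum of $M$, of $\inf\{t:A_t\ge M\}$, and of the exit time from the annulus $\{a^2<|y|<1\}$. Fix $m$, let $l$ be the last index with $m_l=m$, and let $F$ be the union of the finitely many traps of index at most $l$. Then $U_J\setminus F\subset U_{2m}$. Hence, in the annulus and outside $F$,
\begin{equation}\label{sub}
\tfrac12\Delta u_l+b\cdot\nabla u_l\ge-\Lambda\big((g-g^\gamma)^++f1_{U_{2m}}\big).
\end{equation}

When $X$ first enters $F$, select by a fixed rule a trap containing its position, and wait until $X$ leaves the corresponding ball $B(z,\varrho_k)$. Then repeat this procedure. Each completed waiting interval requires a displacement of at least $\varrho_l/2$, so only finitely many occur before $\sigma$. By \eqref{well}, the increment of $u_l(X)$ over a completed interval is positive. At most one interval is interrupted by $\sigma$, and there the increment is at least $-2\Lambda\varrho_1$.

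On the rest of $[0,\sigma]$ we use It\^o's formula and \eqref{sub}. The stochastic integral over this set of times has a bounded predictable integrand, and so it has mean zero. We obtain
\[
Eh(X_\sigma)\ge h(x)-CJ^{-3}-\Lambda E\int_0^\sigma\big((g-g^\gamma)^++f1_{U_{2m}}\big)(X_t)\,dt.
\]
As $\gamma\to0$ and $m\to\infty$, the function in the last integral tends to zero a.e.\ in $\R^d$, and it is bounded by $2|b|$. Since $A_\sigma\le M$, the last term tends to zero by Proposition \ref{occ}(i) and dominated convergence. Therefore
\[
P(|X_\sigma|=a^2)\le a^{d-2}+CJ^{-3}\le1/8
\]
for large $J$. We conclude by letting $M\to\infty$.
\end{proof}

Estimates on single annuli are combined by the usual gambler's ruin argument.

\begin{prop}\label{ruin}
Let $z\in\R^d$ and let $0\le i<k<n$ be integers. Suppose that, for $i<l<n$, every solution starting on $\partial B(z,a^l)$ reaches $\overline B(z,a^{l+1})$ before leaving $B(z,a^{l-1})$ with probability at most $p_l\in[1/8,1)$. Then a solution starting outside $B(z,a^k)$ reaches $\overline B(z,a^n)$ before leaving $B(z,a^i)$ with probability at most
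\[
7^{k-i}\prod_{i<l<n}\frac{p_l}{1-p_l}.
\]
\end{prop}
\begin{proof}
By restarting, we may assume that the solution starts on $\partial B(z,a^k)$. Put
\[
w_l=\prod_{i<q\le l}\frac{1-p_q}{p_q},\qquad\phi(l)=\sum_{i\le q<l}w_q.
\]
Then $\phi$ is increasing, $\phi(i)=0$, and $p_l\phi(l+1)+(1-p_l)\phi(l-1)=\phi(l)$. Record $\phi(l)$ at the successive visits to different spheres $\partial B(z,a^l)$, stopping at $l=i$ or $l=n$. Record $0$ if the next visit never occurs. This sequence is a nonnegative supermartingale. So the probability is at most $\phi(k)/\phi(n)\le7^{k-i}/w_{n-1}$.
\end{proof}

We can now show that the energy of a solution starting outside $N$ cannot jump to infinity. The classical Girsanov argument (see \cite[Chapter 7]{ls}) then identifies the solution before $\zeta$. When $I_t<\infty$, put
\[
\mathcal Z_t=\exp\Big(\int_0^tb(X_s)\cdot dX_s-\tfrac12I_t\Big).
\]

\begin{theo}\label{girs}
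Suppose that \eqref{hyp} holds, $x\notin N$ and $P\in\PP(x)$. Almost surely, every $t$ with $I_t<\infty$ satisfies $t<\zeta$ and $X_t\notin N$. Let $\tau$ be the exit time from an open set, or its minimum with a constant, and let $F\ge0$ be a Borel function of $(\tau,X_{\cdot\wedge\tau})$. Then
\begin{equation}\label{G}
E[F;\ \tau<\zeta]=\W_x[F\mathcal Z_\tau;\ \tau<\infty,\ I_\tau<\infty].
\end{equation}
\end{theo}
\begin{proof}
We first show that $\zeta>0$ a.s. Take $f=|b|1_{B_\ell}$ with $\ell>|x|+2$. Let $J$ be a large multiple of $4$, such that $J^{-8}\le\delta_1$ and $\operatorname{dist}(x,V_j)\ge r_j^{1/2}$ for $j\ge J$. Put $B=B(x,r_J/4)$.

If $z\in S_j\cap V_q$ with $J\le q<j$, then $B(z,4r_j)\subset B(z',4r_q)$ for some $z'\in S_q$. Hence $U_J$ is covered by the balls $B(z,4r_j)$, $z\in S_j$, $j\ge J$, for which
\[
\Theta(z,r_q)<\delta_1\qquad\text{whenever }J\le q<j.
\]
If such a ball meets $B$, then $r_j^{1/2}\le|x-z|\le r_J/4+4r_j$. It follows that $|x-z|\le r_J/2$ and $B\subset B(z,r_J)$. We apply Proposition \ref{ruin} with $i=J/4$, $k=\lceil j/8\rceil$ and $n=\lfloor j/4\rfloor-1$. By Theorem \ref{barrier} and scaling we may take all $p_l=1/8$. So the ball is entered before $\tau_B$ with probability at most $C7^{-j/8}$, and
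\[
P(T_{U_J}<\tau_B)\le C\sum_{j\ge J}j^{4d}7^{-j/8}.
\]
On the other hand, the energy up to $T_{U_J}\wedge\tau_B$ is finite by \eqref{kato} and Proposition \ref{occ}(ii). Letting $J\to\infty$, we get $P(\zeta>0)=1$.

Now put $\sigma_n=n\wedge\inf\{t:I_t\ge n\}$. By monotone convergence $I_{\sigma_n}\le n$. By Girsanov's theorem, under the equivalent probability $\mathcal Z_{\sigma_n}^{-1}P$ the process
\[
\widetilde X_t=x+W_t+\int_0^{t\wedge\sigma_n}b(X_s)\,ds
\]
is a Brownian motion. It agrees with $X$ up to $\sigma_n$. Since $N$ is polar, $X_t\notin N$ for $t\le\sigma_n$. Restarting at $\sigma_n$ and using the first part, we find that $\sigma_n<\zeta$. Every $t$ with $I_t<\infty$ is at most $\sigma_n$ for large $n$, so the first assertion follows.

As $\sigma_n<\zeta$, we have $I_{\sigma_n}=n$ on $\{\sigma_n<n\}$. Thus $\sigma_n$ takes the same value on the paths $X$ and $\widetilde X$. Consequently
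\[
E[F;\ \tau<n,\ I_\tau<n]=\W_x[F\mathcal Z_\tau;\ \tau<n,\ I_\tau<n],
\]
and \eqref{G} follows as $n\to\infty$.
\end{proof}

The right-hand side of \eqref{G} is a Borel function of $x$ and does not depend on $P$. It also gives lower bounds. Let $f=|b|1_B$ for a ball $B$, let $y\in B\setminus N$ satisfy $\Pi(y)<\infty$, and let $\tau\le\tau_B$ be as in Theorem \ref{girs}. Then $\W_yI_\tau\le C\Pi(y)$, so that
\[
\W_y|\log\mathcal Z_\tau|\le L:=C\big(\Pi(y)^{1/2}+\Pi(y)\big).
\]
Let $F$ be an event determined by the path up to $\tau$, with $q=\W_y(F)>0$. Using $e^s\ge1+s$ and Jensen's inequality, we get
\begin{equation}\label{low}
P(F,\ \tau<\infty)\ge\max\{q-L,\ qe^{-L/q}\}\qquad\text{for all }P\in\PP(y).
\end{equation}
The next proposition transfers these bounds to arbitrary starting points.

\begin{prop}\label{steer}
Suppose that \eqref{hyp} holds, and let $f=|b|1_{B_1}$ satisfy $\|f\|_{d,\infty}\le K$. Let $P\in\PP(x)$, and let $\tau$ be the exit time from $\{a^2<|y|<1\}$.
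\begin{itemize}
\item[(i)] There is $p_0=p_0(d,K)\in(0,1/2]$ such that, if $|x|=a$, then
\[
P(\tau<\infty,\ |X_\tau|=1)\ge p_0P(\tau<\infty).
\]
\item[(ii)] If $0<s<1/8$ and $|x|,|x'|\in[1/4,1/2]$, then
\[
P\big(T_{\overline B(x',s)}<\tau\big)\ge c(d,K,s)\,P(\tau<\infty),\qquad c(d,K,s)>0.
\]
\item[(iii)] For $0<\eta<1/4$ there is $\delta_\eta=\delta(d,K,\eta)>0$ with the following property. If $\int f^2<\delta_\eta$, $|x|\le\eta$ and $\tau_{B_1}<\infty$ a.s., then the law of $X_{\tau_{B_1}}$ is within $C\eta$, in total variation, of the uniform distribution on $\partial B_1$.
\end{itemize}
\end{prop}
\begin{proof}
Given $\eta$, choose $J=J(d,K,\eta)$ so large that the term $CJ^{-7}$ in \eqref{pot} is at most $\eta^2$, and that $U_J\cup N$ is covered by open balls whose diameters have sum less than $\eta$. Let $\gamma$ be the exit time from the union of these balls. The values $|X_t-x|$, $t<\gamma$, form an interval of length less than $\eta$. Hence $X$ stays in $\overline B(x,\eta)$ up to $\gamma$. On $\{\gamma<\infty\}$ we have
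\[
X_\gamma\notin N,\qquad\Pi(X_\gamma)\le\eta^2+2^{Jd}\int f^2 .
\]

For (i) and (ii) take $\eta=a/2$. Then $\gamma<\infty$ on $\{\tau<\infty\}$, and $\Pi(X_\gamma)\le C$ by \eqref{hl}. For Brownian motion starting at $X_\gamma$, the events in question have probability bounded below, in terms of $d$ in case (i) and of $d,s$ in case (ii). We restart at $\gamma$ and use the second bound in \eqref{low}.

For (iii) take $\delta_\eta=2^{-Jd}\eta^2$. Then $\gamma<\infty$ a.s., $|X_\gamma|\le2\eta$ and $L\le C\eta$. By the first bound in \eqref{low}, the conditional exit law is within $C\eta$ of the harmonic measure at $X_\gamma$. By Poisson's formula, the latter is within $C\eta$ of the uniform distribution.
\end{proof}

\section{Proofs of the regularity and uniqueness theorems}

In this section \eqref{hyp} is assumed. We fix an integer $\ell\ge3$ and put
\[
f=|b|1_{B_\ell},\qquad K=\|f\|_{d,\infty},\qquad D=B_{\ell-2}.
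\]
We first identify the singular points. They are the points at which $b$ concentrates on a fixed proportion of the scales.

\begin{prop}\label{sing}
There is a finite set $\Sigma_\ell$ with the following property. If $G\subset D$ is open, $\operatorname{diam}G\le1/4$ and $\overline G\cap\Sigma_\ell=\emptyset$, then $\tau_G<\zeta$ a.s.\ for every solution starting in $G\setminus N$. In particular $\tau_G<\infty$ a.s.
\end{prop}
\begin{proof}
Let $n_k(z)$ be the number of $l\in\{1,\dots,k\}$ with $\Theta(z,a^{l-1})\ge\delta_1$. Define $\theta>0$ by $(7/p_0)^\theta=7^{1/4}$, and put
\[
F_k=\{z:n_k(z)\ge\theta k\},\qquad\Sigma_\ell=\bigcup_{k_0\ge1}\bigcap_{k\ge k_0}F_k.
\]
The sets $F_k$ are closed. Let $z_1,\dots,z_m$ be distinct points of $\Sigma_\ell$. For large $l$ they are $2a^{l-1}$-separated, so Proposition \ref{count} gives
\[
m\theta k\le\sum_in_k(z_i)\le C\delta_1^{-d/2}k+O(1)\qquad\text{as }k\to\infty.
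\]
Hence $\Sigma_\ell$ is finite.

Let $x\in G\setminus N$ and $P\in\PP(x)$. We claim that
\begin{equation}\label{avoid}
P(T_{U_J}<\tau_G)\to0\qquad\text{as }J\to\infty.
\end{equation}
Put $V_j'=V_j\setminus F_{\lfloor j/4\rfloor}$, and let $O_j$ be its open $2r_j$-neighborhood. By Proposition \ref{count}, $O_j$ is covered by at most $Cj^{4d}$ balls $B(z,4r_j)$ with $z\in V_j'$. For large $j$ we have $|x-z|\ge r_j^{1/2}$, and $G\subset B(z,1)\subset B_\ell$ if the ball meets $G$.

We apply Proposition \ref{ruin} with $i=0$, $k=\lceil j/8\rceil$ and $n=\lfloor j/4\rfloor-1$. By Theorem \ref{barrier} we may take $p_l=1/8$ when $\Theta(z,a^{l-1})<\delta_1$. By Proposition \ref{steer}(i) we may take $p_l=1-p_0$ otherwise, and this happens for at most $\theta j/4$ indices. Thus, for large $j$,
\begin{equation}\label{Oj}
P(T_{O_j}<\tau_G)\le Cj^{4d}\,7^{j/8}\,7^{-j/4}(7/p_0)^{\theta j/4}=Cj^{4d}7^{-j/16}.
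\end{equation}

Fix a large $k_0$, with $(4k_0)^{-8}\le\delta_1$. By compactness, some finite intersection $\bigcap_{k_0\le k\le k_1}F_k$ is disjoint from $\overline G$, and hence from a neighborhood of $\overline G$. Let $J$ be large, $j\ge J$, and let $z\in S_j$ be such that $B(z,2r_j)$ meets $G$. Then $z\notin F_k$ for some $k\in[k_0,\lfloor j/4\rfloor]$, and we take the largest such $k$. If $k=\lfloor j/4\rfloor$, then $z\in V_j'$. Otherwise $z\in F_{k+1}\setminus F_k$. In this case $\Theta(z,a^k)\ge\delta_1$, and so $z\in V'_{4k}$. Therefore
\[
U_J\cap G\subset\bigcup_{j\ge4k_0}O_j
\]
for large $J$. Since $k_0$ is arbitrarily large, \eqref{Oj} proves \eqref{avoid}.

Now fix a large $J$ and put $\sigma=T_{U_J}\wedge\tau_G$. We restart after each displacement of length $r_J/4$; only finitely many of these occur in a bounded time. By \eqref{kato} and Proposition \ref{occ}(ii), $I_{t\wedge\sigma}<\infty$ for all $t$. By Theorem \ref{girs}, $X_t\notin N\cup U_J$ on $\{t<\sigma\}$. On this event, \eqref{pot} and \eqref{low} show that the conditional probability of leaving $G$ within one more unit of time is at least a positive constant, independent of $t$. Hence $\sigma<\infty$ a.s., and $\sigma<\zeta$ by Theorem \ref{girs}. The conclusion follows from \eqref{avoid}.
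\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Let $P\in\PP(x)$, with $x$ arbitrary. By Proposition \ref{occ}(i), there is a countable dense set of times $t$ with $P(X_t\in N)=0$. If $x\notin N$, we include $t=0$. We restart at these times and apply Proposition \ref{sing}. Using all the admissible balls with rational center and radius, we get:
\begin{itemize}
\item[(a)] almost surely, every $s>0$ with $X_s\in D\setminus\Sigma_\ell$ has a neighborhood on which $|b(X)|^2$ is integrable and $X$ avoids $N$; if $x\notin N$, the same holds for $s=0$.
\end{itemize}
Restarting at times which tend to zero, we also get:
\begin{itemize}
\item[(b)] for every $G$ as in Proposition \ref{sing}, $\tau_G<\infty$ a.s., whatever the starting point.
\end{itemize}
By (a) and the compactness of $[s,t]$, the theorem holds with
\[
\Sigma=\bigcup_{\ell\ge3}\{z\in\Sigma_\ell:\ell-3\le|z|<\ell-2\}.\qedhere
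\]
\end{proof}

The next step is to show that there is only one way of leaving a point.

\begin{prop}\label{entr}
Let $B=B(z,a^i)$, $i\ge1$, satisfy $\overline B\subset D$ and $\overline B\cap\Sigma_\ell\subset\{z\}$. There is a probability measure $\nu$ on $\partial B$ such that
\[
P(\tau_B<\infty,\ X_{\tau_B}\in\Gamma)=\nu(\Gamma)\,P(\tau_B<\infty)
\]
for all $P\in\PP(z)$ and all Borel sets $\Gamma\subset\partial B$.
\end{prop}
\begin{proof}
We may assume that some solution starting at $z$ leaves $B$ with positive probability. Fix $\Gamma$ and write $T=T_{\{z\}}$. For $k>i$, let $\XX_k$ be the set of $x\in\overline B(z,a^k)\setminus(N\cup\{z\})$ with $\PP(x)\ne\emptyset$. For such $x$ and $P\in\PP(x)$, put
\[
h(x)=P(\tau_B<T),\qquad u(x)=P(\tau_B<T,\ X_{\tau_B}\in\Gamma).
\]
By (a), $\tau_B<\zeta$ on $\{\tau_B<T\}$. So, by \eqref{G}, $h$ and $u$ do not depend on $P$ and are restrictions of Borel functions. Let $x\in\XX_k$, and let $\sigma\le\tau_{B(z,a^k)}$ be a stopping time. By (a) and restarting, $X_\sigma\in\XX_k$ a.s.\ on $\{\sigma<T\}$, and every linear combination $w$ of $h$ and $u$ satisfies
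\begin{equation}\label{mean}
w(x)=E[w(X_\sigma);\ \sigma<T].
\end{equation}

\smallskip
\emph{Step 1. A Harnack inequality with an error term.}
We claim that for each $k>i$ there is a sphere $S=\partial B(z,ta^k)$, $1/4<t<1/2$, with the following property. If $w$ is as above and $w\ge0$ on $\XX_k$, then
\begin{equation}\label{harn}
w(x)\ge c\Big(w(x')-\frac{p_0}{16}\sup_{\XX_k}w\Big)\qquad\text{for all }x,x'\in S\cap\XX_k,
\end{equation}
with $c$ independent of $k$.

Rescale $B(z,a^k)$ to $B_1$, and let $\eta$ be small. By Proposition \ref{count}, the set $\{\Theta(\cdot,s)\ge\delta_\eta\}$ is covered by at most $C\delta_\eta^{-d/2}$ balls of radius $2s$. For a suitable $s=s(d,K,\eta)<1/8$, these balls miss some sphere $S=\partial B_t$ with $1/4<t<1/2$. Let $x'\in S\cap\XX_k$. We apply Proposition \ref{steer}(iii) in $B(x',s)$, whose exit time is finite by (b). By \eqref{mean},
\[
w(y)\ge w(x')-C\eta\sup_{\XX_k}w\qquad\text{for }y\in\XX_k\cap\overline B(x',\eta s).
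\]
We fix $\eta$ so that $C\eta\le p_0/16$. By Proposition \ref{steer}(ii) and (b), a solution starting on $S$ reaches $\overline B(x',\eta s)$ before leaving $\{a^2<|y|<1\}$ with probability at least $c$. A second use of \eqref{mean} gives \eqref{harn}.

\smallskip
\emph{Step 2. The ratio $u/h$ has a limit at $z$.}
Put $M_k=\sup_{\XX_k}h$. By our initial assumption, (a) and restarting, $\XX_k$ meets $\partial B(z,a^k)$. Repeated use of Proposition \ref{steer}(i) and (b) gives $M_k\ge p_0^{k-i}$. Hence
\begin{equation}\label{doub}
M_{k+1}\ge\tfrac12p_0M_k\qquad\text{for infinitely many }k.
\end{equation}
Let $\alpha_k$ and $\beta_k$ be the best constants such that $\alpha_kh\le u\le\beta_kh$ on $\XX_k$. The intervals $[\alpha_k,\beta_k]\subset[0,1]$ are nested. Put $\omega_k=\beta_k-\alpha_k$.

Let $k$ be as in \eqref{doub}, and let $S$ be as in Step 1. By \eqref{mean}, $M_{k+1}\le\sup_{S\cap\XX_k}h$. So there is $x'\in S\cap\XX_k$ with $h(x')\ge p_0M_k/4$. The functions $u-\alpha_kh$ and $\beta_kh-u$ are nonnegative on $\XX_k$, and their sum is $\omega_kh$. One of them, which we call $w$, satisfies $w(x')\ge p_0\omega_kM_k/8$. Since $w\le\omega_kM_k$, inequality \eqref{harn} gives
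\[
w\ge\frac{cp_0}{16}\,\omega_kM_k\ge\frac{cp_0}{16}\,\omega_kh\qquad\text{on }S\cap\XX_k.
\]
By \eqref{mean}, the inequality $w\ge cp_0\omega_kh/16$ extends to $\XX_{k+1}$. Thus $\omega_{k+1}\le(1-cp_0/16)\omega_k$ for infinitely many $k$. Consequently $\alpha_k$ and $\beta_k$ have a common limit, which we call $\nu(\Gamma)$.

\smallskip
\emph{Step 3. Conclusion.}
Let $P\in\PP(z)$ and $k>i$. Let $\sigma_1$ be the first visit to $\partial B(z,a^k)$, and let $\sigma_{n+1}$ be the first such visit after the first return to $z$ following $\sigma_n$. On $\{\tau_B<\infty\}$ there is exactly one $n$ such that $\sigma_n<\tau_B$ and $X$ avoids $z$ during $[\sigma_n,\tau_B]$. Hence
\begin{align*}
P(\tau_B<\infty)&=\sum_nE[h(X_{\sigma_n});\ \sigma_n<\tau_B],\\
P(\tau_B<\infty,\ X_{\tau_B}\in\Gamma)&=\sum_nE[u(X_{\sigma_n});\ \sigma_n<\tau_B].
\end{align*}
The second sum lies between $\alpha_k$ and $\beta_k$ times the first. Letting $k\to\infty$ we get the stated identity, which also shows that $\nu$ is a probability measure.
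\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P\in\PP(x)$ and $\ell>|x|+3$. Choose $D'=B_r$, with $\ell-3<r<\ell-2$, such that $\partial D'\cap\Sigma_\ell=\emptyset$. Since $\ell$ is arbitrarily large, it suffices to show that the law of $X_{\cdot\wedge\tau_{D'}}$ does not depend on $P$. Put
\[
\Sigma_0=(\Sigma_\ell\cap D')\cup\{x\},\qquad\tau=\tau_{D'\setminus\Sigma_0}.
\]

Consider a solution starting at $y\in D'\setminus(N\cup\Sigma_0)$. By (a), $t<\zeta$ on $\{t<\tau\}$. Formula \eqref{G}, applied to $\tau\wedge t$, therefore determines the law of the path killed at $\tau$. By continuity it determines the law of the path stopped at $\tau$.

Let $R=a^i$ be so small that the balls $\overline B(z,R)$, $z\in\Sigma_0$, are disjoint and contained in $D'$. Put $\sigma_1=0$. If $\sigma_n<\infty$ and $X_{\sigma_n}\in\Sigma_0$, define
\[
\sigma_n'=\inf\{t\ge\sigma_n:|X_t-X_{\sigma_n}|=R\},\qquad\sigma_{n+1}=\inf\{t\ge\sigma_n':X_t\in\Sigma_0\cup\partial D'\}.
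\]
If $\sigma_n'<\infty$, let $e_n$ be the piece of the path between $\sigma_n'$ and $\sigma_{n+1}$. The sequence ends when a piece reaches $\partial D'$ or has infinite duration.

Condition on $\mathcal F_{\sigma_n}$ and on $\{\sigma_n'<\infty\}$. By Proposition \ref{entr}, the law of the initial point of $e_n$ depends only on $R$ and $z=X_{\sigma_n}$. By (a), this point lies outside $N$. Hence $e_n$ has a law $Q_z$ which depends only on $R$ and $z$, and not on $P$ or $n$. If no solution starting at $z$ ever leaves $B(z,R)$, let $Q_z$ be concentrated on a fixed constant path of infinite duration.

If $\sigma_n<\infty=\sigma_n'$ for some $n$, we generate $e_n$ and the subsequent pieces from the laws $Q_z$, using independent additional randomness. In this way $(e_n)$ becomes a Markov chain whose law does not depend on $P$. Let $Y^R$ be the right-continuous process obtained by running the pieces one after the other, stopped when it reaches $\partial D'$. The law of $Y^R$ does not depend on $P$ either.

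Fix $t\ge0$, and let $L_R$ be the time spent by $X$ in $\bigcup_{z\in\Sigma_0}\overline B(z,R)$ during $[0,t+1]$. By Proposition \ref{occ}(i), $L_R\to0$ a.s.\ as $R\to0$. The deleted intervals $[\sigma_n,\sigma_n')$ occupy a time at most $L_R$ in $[0,t+1]$. So, on $\{L_R<1\}$, no added piece has been used by time $t$, and
\[
Y^R_t=X_{t'\wedge\tau_{D'}}\qquad\text{for some }t'\in[t,t+L_R].
\]
By the continuity of $X$, the finite-dimensional distributions of $Y^R$ converge to those of $X_{\cdot\wedge\tau_{D'}}$. The latter therefore do not depend on $P$, and the proof is complete.
\end{proof}

\end{document}
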